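\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Caps in $\F_q^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cap is a set of points in $\F_q^n$ or $\PG(n,q)$, no three of which are collinear. Looking at the lines through one point shows that a cap has at most $(1+o(1))q^{n-1}$ points as $q\to\infty$, and this is sharp for $n=2$ and $n=3$. We prove that, for every $q\geq 3$ and every $n$, a cap has
\[
O\left(\frac{q^{n-1}}{n^{1/48}}\right)
\]
points, with an absolute implied constant. The leading coefficient therefore tends to zero with the dimension, uniformly over all fields. We also show that it is at most $1/2$ as soon as $n\geq 4$.

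With the help of hypergraph containers, we deduce corresponding bounds for the number of caps and for the largest cap in a random set.
\end{abstract}

\section{Introduction}

\subsection{Basics}

Let $q$ be a prime power. A \emph{cap} is a subset of the projective space $\PG(n,q)$ with at most two points on each line. When $n=2$ it is called an \emph{arc}. Write $m(n,q)$ for the largest size of a cap in $\PG(n,q)$. Every upper bound for $m(n,q)$ applies also to subsets of $\F_q^n$.

Roche-Newton and Warren \cite{RW} asked how many arcs there are, and how large an arc can be found in a random set. Their estimates were sharpened in \cite{BR,CLNZ,N}, and both questions were studied for caps by Mattheus and Van de Voorde \cite{MV}. The sharp answers in low dimensions rest on the fact that $m(2,q)$ and $m(3,q)$ are known \cite{B,Q}. For $n\geq4$ the order of magnitude of $m(n,q)$ is unknown, and this older problem is our main subject.

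There are two easy bounds. A product of affine caps is a cap, so one can multiply together parabolas in $\F_q^2$ and elliptic paraboloids in $\F_q^3$. In the other direction, each line through a point of a cap contains at most one further point of it. Hence
\begin{equation}\label{trivial}
q^{\lfloor 2n/3\rfloor}\leq m(n,q)\leq \frac{q^n-1}{q-1}+1 .
\end{equation}

The upper bound has been improved in two ways. Geometric arguments going back to Segre are surveyed in \cite{HS}; see also \cite{STV}. For general $q$ they affect only the lower order terms. For prime $q$, Voloch's theorem on arcs \cite{V} leads to a leading coefficient slightly below $1$.

The second way is to regard a cap as a set without solutions to one linear equation. Fourier analysis then gives $m(n,q)=O(q^n/n)$ for $q\geq3$ \cite{M,BE}, and the polynomial method \cite{CLP,EG} gives a saving which is exponential in $n$. However, even the latter beats \eqref{trivial} only when $n$ is at least of the order of the logarithm of the characteristic. To the best of our knowledge, there was no value of $n$ for which
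\[
\limsup_{q\to\infty}\frac{m(n,q)}{q^{n-1}}
\]
was known to be smaller than $1$.

\subsection{The size of a cap}

Our main result shows that this quantity tends to zero as $n$ grows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for all $n\geq2$ and all prime powers $q\geq3$,
\[
m(n,q)\leq C\,\frac{q^{n-1}}{n^{1/48}}.
\]
\end{theorem}

The case $q=2$ has to be excluded, because the complement of a hyperplane is then a cap. The exponent $1/48$ has not been optimised. Theorem \ref{thm:main} has content only in large dimensions, but a shorter argument halves the bound in the first open dimension.

\begin{theorem}\label{thm:half}
For all $n\geq4$ and all prime powers $q$,
\[
m(n,q)\leq \frac12 q^{n-1}+O(q^{n-2}),
\]
with an absolute implied constant. In particular, $m(4,q)\leq q^3/2+O(q^2)$.
\end{theorem}

Neither theorem lowers the exponent $n-1$. We expect that it can be lowered, but we have not been able to prove that $m(n,q)=o(q^{n-1})$ for any fixed $n$.

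Both results can be read as statements about codes. The columns of a parity check matrix of a linear code with minimum distance at least $4$ form a cap. Such a code over $\F_q$, with redundancy $n+1$, therefore has length at most $m(n,q)$.

\subsubsection*{Notation}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\leq CY$ for a constant $C$. This constant is absolute, except in Section \ref{sec:count}, where it may depend on $n$ and $\epsilon$. The symbol $\E$ denotes an average or an expectation.

\subsection{Counting caps, and caps in a random set}

A set is \emph{$p$-random} if it contains each point independently with probability $p$. The usual supersaturation argument, which counts triples on the lines through a point, says nothing about sets with fewer than $q^{n-1}$ points. Theorems \ref{thm:main} and \ref{thm:half} let us go below this size in both of the problems from \cite{RW}.

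\begin{theorem}\label{thm:count}
Fix $n\geq5$, and put $\gamma_n=\min\{1/2,\,C'n^{-1/48}\}$, where $C'$ is a suitable absolute constant. The following hold as $q\to\infty$.
\begin{itemize}
\item The number of caps in $\PG(n,q)$ is at most $2^{(\gamma_n+o(1))q^{n-1}}$.
\item If $p\geq q^{-1/5}$ then, with probability tending to $1$, every cap in a $p$-random subset of $\PG(n,q)$ has at most $(\gamma_n+o(1))pq^{n-1}$ points.
\end{itemize}
\end{theorem}

\subsection{Secants, hyperplanes and non-smoothing sets}

We use two properties of a cap $A$ with about $q^{n-1}$ points. The first is that no secant passes through a third point of $A$. This forces about $q^2$ hyperplanes to contain noticeably too few points of $A$. The second is that a point outside $A$ lies on at most $|A|/2$ secants, which is only a constant multiple of the average. This implies that the deficient hyperplanes satisfy few linear relations of any length up to $n$.

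A set with few long additive relations, compared with its number of short ones, is called \emph{additively non-smoothing}. This notion was introduced by Bateman and Katz \cite{BK} in their work on caps in $\F_3^n$, and was developed by Bloom and Sisask \cite{BS}. Their structure theorems lose factors which grow with $q$, and we cannot afford this. The main new ingredient is Lemma \ref{lem:key}, which uses relations of large constant length and loses only constants. It yields a hyperplane containing too many points of $A$. We then iterate, following the density increment scheme of Roth and Meshulam \cite{M}.

Theorem \ref{thm:half} uses instead the fact that a product of functions with non-negative Fourier coefficients has non-negative mean. This is the principle behind the Krein conditions for association schemes, and behind the unbalancing step of Kelley and Meka \cite{KM}.

\subsection{The structure of the rest of this paper}

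Section \ref{sec:tools} contains the Fourier analysis of a cap and the lemma on non-smoothing sets. Theorems \ref{thm:main} and \ref{thm:half} are proved in Section \ref{sec:proofs}. Theorem \ref{thm:count} is proved in Section \ref{sec:count}.

\section{Secants and additive relations}\label{sec:tools}

\subsection{The Fourier transform of a cap}

Put $V=\F_q^{n+1}$, $N=|V|$ and $Q=q-1$, and fix a non-trivial additive character $\chi$ of $\F_q$. Let $A$ be a cap in $\PG(n,q)$ with $k\geq 1$ points. We measure its size by
\[
\delta=\delta(A)=\frac{kQ^2}{q^{n+1}}.
\]
Thus $\delta q^{n-1}\leq k\leq4\delta q^{n-1}$. For $n\geq2$, the bound \eqref{trivial} gives $kQ^2\leq Q(q^n+q-2)\leq q^{n+1}$, so that $\delta\leq1$.

Let $\tilde A\subset V\setminus\{0\}$ be the set of the $Qk$ vectors representing points of $A$, and define
\[
r(z)=|\{(u,v)\in\tilde A^2:u+v=z\}|.
\]
The average of $r$ over $V$ is $Q^2k^2/N=\delta k$. For $\xi\in V\setminus\{0\}$, let $H_\xi$ be the hyperplane with equation $\xi\cdot v=0$, and define
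\[
x(\xi)=\frac{q|A\cap H_\xi|}{k}-1 .
\]
Regarding $A\cap H_\xi$ as a cap in $\PG(n-1,q)$, we have
\begin{equation}\label{section}
\delta(A\cap H_\xi)=(1+x(\xi))\,\delta .
\end{equation}
Summing over the multiples of each vector gives
\begin{equation}\label{fourier}
\sum_{v\in\tilde A}\chi(\xi\cdot v)=q|A\cap H_\xi|-k=k\,x(\xi)\qquad(\xi\neq0).
\end{equation}
Fourier inversion now shows that the function $h=r/(\delta k)-1$ satisfies
\begin{equation}\label{hdef}
h(z)=\sum_{\xi\neq0}\frac{x(\xi)^2}{Q^2}\,\chi(\xi\cdot z).
\end{equation}

\begin{lemma}\label{lem:basic}
Suppose that $n\geq3$ and $\delta k\geq2q$. Then the following hold.
\begin{enumerate}
\item[(a)] We have $r(0)=Qk$, $r(z)=q-2$ for $z\in\tilde A$, and $r(z)\leq k$ for all $z\neq0$.
\item[(b)] We have $-1\leq x(\xi)\leq1/\delta$ for all $\xi\neq0$.
\item[(c)] We have
\[
\sum_{\xi\neq0}x(\xi)^2\leq\frac{Q^3}{\delta},\qquad
\sum_{\xi\neq0}x(\xi)^3=-\left(1-\frac{q-2}{\delta k}\right)Q^3 .
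\]
\item[(d)] For every even $m$ with $2\leq m\leq n$, we have $\E_{z\in V}\,h(z)^m\leq2\delta^{-m-1}/Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The value at $0$ is clear. Suppose that $u+v=z\neq 0$, where $u,v\in\tilde A$. If $z\in\tilde A$, then $u$ and $v$ are multiples of $z$, since otherwise we would have three distinct collinear points of $A$. This leaves $q-2\leq k$ possibilities.

If $z\notin\tilde A$, then the points $[u],[v],[z]$ are distinct and collinear. The point $[u]$ determines $[v]$, as the only other point of $A$ on the line through $[u]$ and $[z]$. These two points determine the vectors $u$ and $v$. Hence $r(z)\leq k$.

(b) This follows from \eqref{section}, because the left side of \eqref{section} lies in $[0,1]$.

(c) By \eqref{fourier} and Parseval's identity, $k^2\sum x(\xi)^2\leq NQk$. By (a), there are $Qk(q-2)$ triples in $\tilde A^3$ with sum zero, and so
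\[
(Qk)^3+k^3\sum_{\xi\neq0}x(\xi)^3=NQk(q-2).
\]
Substituting $N=kQ^2/\delta$ gives both claims.

(d) By \eqref{hdef}, (b) and (c),
\[
\E\,h^2=Q^{-4}\sum_{\xi\neq0}x(\xi)^4\leq\delta^{-3}/Q.
\]
By (a), $|h(z)|\leq1/\delta$ for $z\neq0$, and $|h(0)|\leq Q/\delta$. Since $Q^{m+1}\leq N$, it follows that
\[
\E\,h^m\leq\delta^{2-m}\,\E\,h^2+\frac{(Q/\delta)^m}{N}\leq\frac{2\delta^{-m-1}}{Q}.\qedhere
\]
\end{proof}

\subsection{A lemma on non-smoothing sets}

For a finite subset $S$ of an abelian group, let $T_m(S)$ be the number of $m$-tuples in $S^m$ with sum zero, and put
\[
\rho(\eta)=|\{(a,b)\in S^2:a+b=\eta\}|.
\]
If $S=-S$, then $\rho(-\eta)=\rho(\eta)$ and $T_4(S)=\sum_\eta\rho(\eta)^2$. The next lemma says that, if $S$ has few long relations, then sums with few representations contribute little to $T_4(S)$.

\begin{lemma}\label{lem:key}
Let $K\geq2^8$ be an integer, let $Q>0$, and put $m=4K^9$. Let $S=-S$ be a finite subset of an abelian group such that
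\[
|S|\leq KQ^3\qquad\text{and}\qquad T_m(S)\leq K^mQ^{2m-1}.
\]
Define $P=\{\eta:\rho(\eta)\leq Q^2/K^6\}$. Then
\[
\sum_{\eta\in P}\rho(\eta)^2\leq\frac{Q^7}{K}.
\]
\end{lemma}

The idea is to lengthen a relation by replacing one term with three terms having the same sum. If two of the new terms have their sum in $P$, then the longer relation can seldom be shortened again in two different ways. This makes the number of relations grow factorially with their length.

\begin{proof}
Suppose that the conclusion fails, and put $\ell=K^9$ and $\Delta=Q^4/(8K^2)$. Call $(a,b,c,d)\in S^4$ \emph{poor} if $a+b+c+d=0$ and $a+b\in P$. There are more than $Q^7/K$ poor quadruples. The set of them is invariant under negation, under exchanging $a$ with $b$, and under exchanging $(a,b)$ with $(c,d)$. These exchanges act transitively on the four positions.

\textbf{Step 1: pruning.} As long as some element $\xi$ is the last entry of fewer than $\Delta$ poor quadruples formed from the remaining elements, delete $\xi$ and $-\xi$. By the symmetries above, we lose fewer than $4\Delta$ poor quadruples per deleted element. The total loss is at most $4\Delta KQ^3=Q^7/(2K)$. Let $S'=-S'$ be the set which remains, and write $t_j=T_j(S')$. Then
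\begin{equation}\label{base}
t_4\geq\frac{Q^7}{2K}\geq\Delta Q^3.
\end{equation}

Call $(\sigma,a,b)\in (S')^3$ \emph{contractible} if $\sigma+a+b\in S'$ and $a+b\in P$. Every $\xi\in S'$ is the sum of at least $\Delta$ contractible triples, because $-\xi$ is the last entry of at least $\Delta$ poor quadruples $(a,b,\sigma,-\xi)$ from $S'$.

Let $j\geq4$. Take a zero-sum $(j-2)$-tuple from $S'$, and replace its first entry by a contractible triple with that sum. Different choices give different $j$-tuples. Hence, for any three prescribed positions, at least $\Delta t_{j-2}$ zero-sum $j$-tuples from $S'$ have a contractible triple in those positions. In particular,
\begin{equation}\label{weak}
t_j\geq\Delta t_{j-2}.
\end{equation}

\textbf{Step 2: two contractions are rare.} Now let $j\geq2\ell+2$, and write a zero-sum $j$-tuple from $S'$ as
\[
(\sigma,a_1,b_1,\dots,a_\ell,b_\ell,\dots).
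\]
For $1\leq i\leq\ell$, let $\mathcal E_i$ be the set of those tuples in which $(\sigma,a_i,b_i)$ is contractible. We have just seen that $|\mathcal E_i|\geq\Delta t_{j-2}$. We claim that, for $i\neq i'$,
\begin{equation}\label{overlap}
|\mathcal E_i\cap\mathcal E_{i'}|\leq\left(\frac{Q^2}{K^6}\right)^2t_{j-2}.
\end{equation}

Given a tuple in the intersection, replace the three entries $\sigma,a_{i'},b_{i'}$ by their sum $\xi\in S'$. The result is a zero-sum $(j-2)$-tuple from $S'$, which still contains $a_i$ and $b_i$. We count the ways of recovering the original tuple from it.

The element $\eta=a_i+b_i$ is known and lies in $P$. Both $\sigma+\eta$ and $-\sigma$ lie in $S$, and their sum is $\eta$. There are therefore at most $\rho(\eta)\leq Q^2/K^6$ choices for $\sigma$. Once $\sigma$ is chosen, the sum $a_{i'}+b_{i'}=\xi-\sigma$ is known, and it too must lie in $P$. So there are at most $Q^2/K^6$ choices for $(a_{i'},b_{i'})$. This proves \eqref{overlap}.

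\textbf{Step 3: counting.} We have $\ell Q^4/K^{12}=Q^4/K^3\leq\Delta$. By inclusion--exclusion and \eqref{overlap},
\begin{equation}\label{strong}
t_j\geq\left(\ell\Delta-\binom{\ell}{2}\frac{Q^4}{K^{12}}\right)t_{j-2}\geq\frac{\ell\Delta}{2}\,t_{j-2}\qquad(j\geq2\ell+2).
\end{equation}
Start from \eqref{base}, apply \eqref{weak} for $j=6,8,\dots,2\ell$, and then apply \eqref{strong} for $j=2\ell+2,\dots,4\ell$. We obtain
\[
t_{4\ell}\geq Q^3\Delta^{2\ell-1}\left(\frac\ell2\right)^\ell
\geq Q^{8\ell-1}\left(\frac{\ell}{128K^4}\right)^\ell
=Q^{8\ell-1}\left(\frac{K^5}{128}\right)^\ell>K^{4\ell}Q^{8\ell-1}.
\]
Since $m=4\ell$ and $t_m\leq T_m(S)$, this contradicts the hypothesis.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{A dense hyperplane section}

\begin{lemma}\label{lem:increment}
Let $A$ be a non-empty cap in $\PG(n,q)$, with $\delta=\delta(A)$. Let $K$ be an integer such that
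\[
K\geq2^{12}\delta^{-4},\qquad n\geq4K^9,\qquad q>64K.
\]
Then some hyperplane $H$ satisfies $\delta(A\cap H)\geq(1+K^{-11})\delta$.
\end{lemma}

\begin{proof}
We have $\delta k\geq\delta^2q^{n-1}\geq q^3/K\geq2q$, so Lemma \ref{lem:basic} applies. Define
\[
S=\{\xi\neq0:x(\xi)\leq-\delta/4\},
\]
and note that $S=-S$. By Lemma \ref{lem:basic}(c), the sum of $|x(\xi)|^3$ over those $\xi$ with $x(\xi)<0$ is at least $Q^3/2$. The terms with $\xi\notin S$ contribute at most $(\delta/4)(Q^3/\delta)=Q^3/4$. Since $|x|\leq1$ on $S$, it follows that
\begin{equation}\label{negative}
\sum_{\xi\in S}x(\xi)\leq-\frac{Q^3}{4}.
\end{equation}

Next we check the hypotheses of Lemma \ref{lem:key}. Lemma \ref{lem:basic}(c) gives $|S|\leq16Q^3/\delta^3\leq KQ^3$. The Fourier coefficients of $h$ in \eqref{hdef} are non-negative, and on $S$ they are at least $(\delta/4Q)^2$. Hence, for even $m$ with $2\leq m\leq n$, Lemma \ref{lem:basic}(d) gives
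\begin{equation}\label{moments}
T_m(S)\leq\left(\frac{4Q}{\delta}\right)^{2m}\E\,h^m\leq2\cdot16^m\delta^{-3m-1}Q^{2m-1}\leq K^mQ^{2m-1}.
\end{equation}
This includes $m=4K^9$, so Lemma \ref{lem:key} applies. Let $\rho$ and $P$ be as in that lemma.

Consider the real-valued function $F(z)=\sum_{\xi\in S}\chi(\xi\cdot z)$. By \eqref{fourier} and \eqref{negative}, its average over $\tilde A$ is at most $-Q^2/4$. The Cauchy--Schwarz inequality and \eqref{fourier} now give
\begin{equation}\label{square}
\frac{Q^4}{16}\leq\E_{z\in\tilde A}F(z)^2=\rho(0)+\frac1Q\sum_{\eta\neq0}\rho(\eta)x(\eta).
\end{equation}

We split the right side into three parts. First, $\rho(0)=|S|\leq KQ^3\leq Q^4/64$. Second, by Cauchy--Schwarz and Lemmas \ref{lem:key} and \ref{lem:basic}(c), the non-zero $\eta\in P$ contribute at most
\[
\frac1Q\left(\frac{Q^7}{K}\right)^{1/2}\left(\frac{Q^3}{\delta}\right)^{1/2}=\frac{Q^4}{\sqrt{K\delta}}\leq\frac{Q^4}{64}.
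\]
The non-zero $\eta\notin P$ must therefore contribute at least $Q^4/32$. On the other hand, \eqref{moments} with $m=4$ shows that
\[
\sum_{\eta\notin P}\rho(\eta)\leq\frac{K^6}{Q^2}\,T_4(S)\leq K^{10}Q^5 .
\]
Consequently some $\eta\neq0$ has $x(\eta)\geq1/(32K^{10})\geq K^{-11}$. By \eqref{section}, we can take $H=H_\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Small fields are covered by the known bound from \cite{M,BE}. We recall its proof, so that the uniformity in $q$ is visible.

\begin{lemma}\label{lem:meshulam}
If $q\geq3$, then $m(n,q)\ll q^n/n$.
\end{lemma}

\begin{proof}
Let $B\subset\F_q^n$ be a cap of the largest possible density $\beta_n$, and fix $t\in\F_q\setminus\{0,1\}$. The equation $tu+(1-t)v=w$ has only the solutions $u=v=w$ in $B$. With $\hat B(\xi)=\E_v1_B(v)\chi(-\xi\cdot v)$, this says that
\[
\sum_\xi\hat B(\xi)\hat B(-t\xi)\hat B((t-1)\xi)=\beta_nq^{-n}.
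\]
By Cauchy--Schwarz and Parseval, some $\xi\neq0$ has $|\hat B(\xi)|\geq\beta_n^2-q^{-n}$. The densities of $B$ on the $q$ level sets of $v\mapsto\xi\cdot v$ have mean $\beta_n$, and their mean absolute deviation is at least $|\hat B(\xi)|$. Hence
\[
\beta_{n-1}\geq\beta_n+\tfrac12(\beta_n^2-3^{-n}).
\]
The sequence $\beta_n$ is non-increasing. If $n$ is large and $\beta_n\geq1/n$, then for $n/2<i\leq n$ we get $\beta_{i-1}\geq\beta_i(1+\beta_i/4)$, and so $1/\beta_i\geq1/\beta_{i-1}+1/5$. Thus $\beta_n\ll1/n$ in every case. Finally, $\PG(n,q)$ is a disjoint union of affine spaces of dimensions $0,1,\dots,n$, so $m(n,q)\leq\sum_{i\leq n}\beta_iq^i\ll q^n/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $q\leq\sqrt n$, then Lemma \ref{lem:meshulam} gives $m(n,q)\ll q^{n-1}/\sqrt n$. Assume that $q>\sqrt n$, and put $K=\lfloor(n/2)^{1/12}\rfloor$. We show that every cap $A$ has $\delta(A)<8K^{-1/4}$. This suffices, since $|A|\leq4\delta(A)q^{n-1}$.

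Suppose that $\delta(A)\geq8K^{-1/4}$. Then $K\geq2^{12}\delta(A)^{-4}\geq2^{12}$, and $q>K^6>64K$. Apply Lemma \ref{lem:increment} repeatedly, $K^{12}$ times, with this value of $K$. Its hypotheses continue to hold, because $\delta$ increases at each step and the dimension never falls below $n-K^{12}\geq K^{12}\geq4K^9$. We arrive at a cap $A'$ with
\[
\delta(A')\geq(1+K^{-11})^{K^{12}}\cdot8K^{-1/4}\geq2^K\cdot8K^{-1/4}>1,
\]
which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{thm:half}}

\begin{proof}[Proof of Theorem \ref{thm:half}]
Let $A$ be a cap of size $k$ in $\PG(n,q)$, where $n\geq4$. By \eqref{trivial} we may assume that $q$ is large. Since $k=\delta q^{n-1}(1+O(1/q))$, it is enough to prove that $\delta\leq1/2+O(1/q)$. We may assume that $\delta\geq1/2$. Then $\delta k\geq q^3/4$, and Lemma \ref{lem:basic} applies.

Let $W=\{\xi\neq0:x(\xi)<0\}$, and define a real-valued function $G$ and a number $\mu$ by
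\[
G(z)=\sum_{\xi\in W}x(\xi)^2\chi(\xi\cdot z),\qquad \mu Q^3=\sum_{\xi\in W}|x(\xi)|^3 .
\]
Lemma \ref{lem:basic}(c) gives $\mu\geq1-O(q^{-2})$ and $0\leq G(0)\leq Q^3/\delta$. Since $|x|\leq1$ on $W$, Parseval's identity gives
\begin{equation}\label{total}
\sum_{z\in V}G(z)^2=N\sum_{\xi\in W}x(\xi)^4\leq\mu NQ^3 .
\end{equation}
By \eqref{fourier}, the sum of $G$ over $\tilde A$ equals $-k\mu Q^3$. Therefore, by Cauchy--Schwarz,
\begin{equation}\label{oncap}
\sum_{z\in\tilde A}G(z)^2\geq\frac{(k\mu Q^3)^2}{Qk}=\delta\mu^2NQ^3 .
\end{equation}

Both $h$ and $G$ have non-negative Fourier coefficients, so $\sum_zh(z)G(z)^2\geq0$. Recalling that $h=r/(\delta k)-1$, and using Lemma \ref{lem:basic}(a), we find that
\[
\delta k\sum_{z\in V}G(z)^2\leq\sum_{z\in V}r(z)G(z)^2
\leq k\sum_{z\in V}G(z)^2-(k-q)\sum_{z\in\tilde A}G(z)^2+Qk\,G(0)^2 .
\]
Rearrange this, insert \eqref{total} and \eqref{oncap}, and divide by $k\mu NQ^3$. As $\delta\leq1$, the result is
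\begin{equation}\label{final}
\left(1-\frac qk\right)\delta\mu\leq1-\delta+\frac{Q^4}{\delta^2\mu N}.
\end{equation}
The last term is $O(1/q)$, because $N\geq q^5$. The left side is at least $\delta-O(q^{-2})$. Hence $2\delta\leq1+O(1/q)$, as required.
\end{proof}

The last term of \eqref{final} is where the dimension enters. When $n=3$ it has constant size, and an elliptic quadric gives asymptotic equality.

\section{Counting caps}\label{sec:count}

\subsection{Containers and supersaturation}

The container method is due to Balogh, Morris and Samotij \cite{BMS} and to Saxton and Thomason \cite{ST}. We apply it iteratively, as is done for arcs in \cite{RW}. A hypergraph is \emph{linear} if any two edges share at most one vertex. The following statement is Corollary 3.6 of \cite{ST} for linear $3$-uniform hypergraphs, with its parameter $\tau$ equal to a large multiple of $d^{-1/2}$.

\begin{theorem}[\cite{ST}]\label{thm:container}
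Let $\cH$ be a linear $3$-uniform hypergraph with $v$ vertices, whose average degree $d$ exceeds a sufficiently large absolute constant. Then there is a family $\cC$ of vertex sets such that
\begin{enumerate}
\item every independent set of $\cH$ is contained in a member of $\cC$;
\item every member of $\cC$ spans at most a quarter of the edges of $\cH$;
\item $\log|\cC|\ll v(\log d)/\sqrt d$.
\end{enumerate}
\end{theorem}

Fix $n\geq5$ and $0<\epsilon<1$, and let $q$ be large. Theorems \ref{thm:main} and \ref{thm:half}, applied in dimension $n-1$, show that for a suitable choice of $C'$,
\begin{equation}\label{gamma}
q\,m(n-1,q)\leq(\gamma_n+o(1))q^{n-1}.
\end{equation}

\begin{lemma}\label{lem:super}
Let $X\subset\PG(n,q)$ have size $Lq^{n-1}$, where $L\geq\gamma_n+\epsilon$, and put $D=\lceil L^2\sqrt q\,\rceil$. Then there is a linear hypergraph on $X$, whose edges are collinear triples, with maximum degree at most $D$ and at least $\epsilon D|X|/96$ edges.
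\end{lemma}

\begin{proof}
Take a maximal linear hypergraph of collinear triples in $X$ with maximum degree at most $D$. Let $X'$ be the set of vertices of degree less than $D$. It suffices to show that $|X'|\leq(1-\epsilon/32)|X|$. Call a pair of points of $X'$ \emph{used} if it lies in an edge. There are at most $D|X'|$ used pairs. By maximality, every collinear triple in $X'$ contains a used pair.

\textbf{Case 1: $L\geq16$.} Suppose that $|X'|\geq|X|/2$. Each point lies on $\theta\leq2q^{n-1}$ lines, and $y=(|X'|-1)/\theta$ is at least $3$. By convexity, each point of $X'$ lies in at least $\theta\binom y2\gg L^2q^{n-1}$ collinear triples of $X'$. However, $X'$ contains at most $qD|X'|\ll L^2q^{3/2}|X'|$ collinear triples in all. This is a contradiction for large $q$, so $|X'|<|X|/2$.

\textbf{Case 2: $L<16$.} A uniformly random hyperplane $H$ contains a given point with probability at least $1/(q+1)$, and a given pair with probability at most $q^{-2}$. Deleting one point from each used pair in $X'\cap H$ leaves a cap. Taking expectations,
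\[
m(n-1,q)\geq|X'|\left(\frac1{q+1}-\frac D{q^2}\right)=(1-o(1))\frac{|X'|}{q}.
\]
By \eqref{gamma}, we get $|X'|\leq|X|-\epsilon q^{n-1}/2\leq(1-\epsilon/32)|X|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Let $X$ be any set of at least $(\gamma_n+\epsilon)q^{n-1}$ points, and apply Theorem \ref{thm:container} to the hypergraph from Lemma \ref{lem:super}. Its average degree has order $L^2\sqrt q$. We obtain $\exp(O(q^{n-5/4}\log q))$ subsets of $X$ such that every cap in $X$ lies in one of them. Each of these subsets fails to span at least three quarters of the edges. Since the maximum degree is at most $D$, it omits at least $\epsilon|X|/128$ points of $X$.

Begin with $X=\PG(n,q)$, and repeat this step inside every container which is still large enough. The process ends after $O(\log q)$ rounds. It produces a family $\cC$ with
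\[
\log|\cC|\ll q^{n-5/4}(\log q)^2,
\]
such that every cap lies in a member of $\cC$, and every member has fewer than $(\gamma_n+\epsilon)q^{n-1}$ points. The number of caps is therefore at most $|\cC|\,2^{(\gamma_n+\epsilon)q^{n-1}}$.

Now let $p\geq q^{-1/5}$. By Chernoff's inequality, a $p$-random set contains more than $(\gamma_n+2\epsilon)pq^{n-1}$ points of a given member of $\cC$ with probability at most $\exp(-cpq^{n-1})$, where $c=c(n,\epsilon)>0$. Since $pq^{n-1}\geq q^{n-6/5}$, a union bound shows that the probability of this happening for some member tends to zero. Both parts of the theorem follow, because $\epsilon$ was arbitrary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.

\bibitem{BK} M. Bateman and N. H. Katz, New bounds on cap sets, \emph{J. Amer. Math. Soc.} 25 (2012), 585--613.

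\bibitem{BR} K. Bhowmick and O. Roche-Newton, Counting arcs in $\F_q^2$, arXiv:2209.03064.

\bibitem{BE} J. Bierbrauer and Y. Edel, Bounds on affine caps, \emph{J. Combin. Des.} 10 (2002), 111--115.

\bibitem{BS} T. F. Bloom and O. Sisask, Breaking the logarithmic barrier in Roth's theorem on arithmetic progressions, arXiv:2007.03528.

\bibitem{B} R. C. Bose, Mathematical theory of the symmetrical factorial design, \emph{Sankhy\=a} 8 (1947), 107--166.

\bibitem{CLNZ} Y. Chen, X. Liu, J. Nie and J. Zeng, Random Tur\'an and counting results for general position sets over finite fields, arXiv:2309.07744.

\bibitem{CLP} E. Croot, V. F. Lev and P. P. Pach, Progression-free sets in $\mathbb Z_4^n$ are exponentially small, \emph{Ann. of Math.} 185 (2017), 331--337.

\bibitem{EG} J. S. Ellenberg and D. Gijswijt, On large subsets of $\F_q^n$ with no three-term arithmetic progression, \emph{Ann. of Math.} 185 (2017), 339--343.

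\bibitem{HS} J. W. P. Hirschfeld and L. Storme, The packing problem in statistics, coding theory and finite projective spaces: update 2001, in \emph{Finite Geometries}, Kluwer, 2001, 201--246.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, arXiv:2302.05537.

\bibitem{MV} S. Mattheus and G. Van de Voorde, Upper bounds for the number of substructures in finite geometries from the container method, arXiv:2404.05305.

\bibitem{M} R. Meshulam, On subsets of finite abelian groups with no 3-term arithmetic progressions, \emph{J. Combin. Theory Ser. A} 71 (1995), 168--172.

\bibitem{N} R. Nenadov, The number of arcs in $\F_q^2$ of a given cardinality, arXiv:2410.21818.

\bibitem{Q} B. Qvist, Some remarks concerning curves of the second degree in a finite plane, \emph{Ann. Acad. Sci. Fennicae Ser. A I} 134 (1952).

\bibitem{RW} O. Roche-Newton and A. Warren, Arcs in $\F_q^2$, \emph{European J. Combin.} 103 (2022), 103512.

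\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015), 925--992.

\bibitem{STV} L. Storme, J. A. Thas and S. K. J. Vereecke, New upper bounds for the sizes of caps in finite projective spaces, \emph{J. Geom.} 73 (2002), 176--193.

\bibitem{V} J. F. Voloch, Arcs in projective planes over prime fields, \emph{J. Geom.} 38 (1990), 198--200.

\end{thebibliography}

\end{document}
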